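\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Fk}{\mathfrak{F}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Am}{A^{\mathrm{mod}}}
\newcommand{\dirac}{\boldsymbol{\delta}}

\begin{document}

\begin{center}
{\LARGE\bf On the edge singularity of an infraparticle\\[1mm] in the massless Nelson model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
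A particle coupled to a massless Bose field is expected to be an infraparticle: the one-particle pole of its response functions should dissolve into a power law governed by the Bloch--Nordsieck exponent. This work proves that law for the translation invariant massless Nelson model with an ultraviolet cut-off, in every dimension and at every value of the coupling. The spectral weight lying within $\epsilon$ of the mass shell is shown to be asymptotic to a positive constant times $\epsilon^{\Delta}$, both for the one-particle spectral function and for the dynamic structure factor. The exponent and the universal part of the amplitude are explicit functions of the exact velocities. The result holds at zero momentum and for all momenta $|P|<1$ outside a set of radii of Hausdorff dimension zero. The method resembles, in infinite dimension, Kozlowski's reduction of threshold singularities to a $\beta$-like model integral over equal velocity configurations. It uses neither integrability nor perturbation theory.
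\end{abstract}

\tableofcontents

\section{An outline of the problem and main results}

\subsection{The massless Nelson model}

A charged particle cannot be separated from the soft quanta of the massless field to which it is coupled. The standard model of this effect in which the particle is allowed to recoil is Nelson's \cite{Nel}. Fix $d\geq1$ and $\Lambda>0$, put $B=\{k\in\R^d: 0<|k|\leq\Lambda\}$, and let $\Fk$ be the bosonic Fock space over $L^2(B)$, with vacuum $\Omega$. At total momentum $P\in\R^d$, the Hamiltonian is
\begin{equation}\label{H}
H(P)=\tfrac12|P-P_f|^2+\dd\Gamma(|k|)-a(v)-a^*(v),\qquad P_f=\dd\Gamma(k),\qquad v(k)=g(|k|)\,|k|^{1-d/2}.
\end{equation}
The coupling function $g$ is Lipschitz on $[0,\Lambda]$ and strictly positive on $[0,\Lambda)$, and $g_0=g(0)$. \emph{It is not assumed to be small.} Bosons with $|k|>\Lambda$ are omitted since they decouple. For $d=3$ this is the usual massless Nelson model. For $d=1$ it describes a mobile impurity coupled to the density modes of a Luttinger liquid.

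In polar coordinates $k=rn$ one has
\begin{equation}\label{polar}
v(k)^2\,\dd k=g(r)^2\,r\,\dd r\,\dd n,
\end{equation}
where $\dd n$ is the surface measure on $S^{d-1}$, or the counting measure on $\{\pm1\}$ if $d=1$. Thus $v$ and $|k|^{-1/2}v$ are square integrable, so that $H(P)$ is bounded from below and self-adjoint on the domain of the uncoupled operator. On the other hand, $|k|^{-1}v$ just fails to be square integrable, which is the source of the infrared problem. The \emph{mass shell} is $E(P)=\inf\operatorname{spec}H(P)$.

\subsubsection{Singularities of response functions}

I shall consider two response functions, with energies counted from the mass shell.
\begin{itemize}
\item The \emph{spectral function} $\mu_P$ is the spectral measure of $H(P)-E(P)$ in the vector $\Omega$. It gives the energy distribution of a bare particle injected with momentum $P$.
\item For the \emph{dynamic structure factor}, one lets the particle relax at momentum $P'$ and then kicks it to momentum $P$. Let $\mu^{(t)}_{P,P'}$ be the spectral measure of $H(P)-E(P)$ in the vector $e^{-tH(P')}\Omega/\|e^{-tH(P')}\Omega\|$. Then $\mu_{P,P'}$ is the weak limit of $\mu^{(t)}_{P,P'}$ as $t\to+\infty$. Its existence is part of the result.
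\end{itemize}
For a stable particle and massive bosons, these measures have an atom at $0$. In the massless case one expects instead that the mass of $[0,\epsilon]$ behaves as $\epsilon^{\Delta}$, where $\Delta$ can be computed as if the particle moved on a straight line. This is the quantitative content of the infraparticle picture \cite{BN,Sch}. To my knowledge it has not been proven for the Nelson model, even at weak coupling.

\subsection{The main achievement of the work}

This work establishes the power law, with its exact exponent and with a finite, non-zero amplitude.

The form of the amplitude is modelled on Kozlowski's study of the XXZ chain \cite{Koz}. There, each term of a form factor series is a finite dimensional integral whose singularity is found in two moves. One first shows that only configurations in which all massive excitations share one velocity matter. One then rectifies the integrand around those configurations. What is left is an explicit $\beta$-like model integral, multiplied by a renormalised form factor.

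The present analysis resembles this scheme, but concerns an integral over arbitrarily many bosons. The role of the different massive excitations is played by the same particle at different times: the relevant configurations are those in which its mean velocity takes the same value on all long time intervals. The Morse and Malgrange theorems on which \cite{Koz} relies are not available here, and the theorems of that paper are not used as an input. The rectification is done by completing a square around the \emph{exact} velocity. The other configurations are controlled by a concentration bound that requires only a one-sided regularity of $E$ at a single point. Such regularity follows from concavity, which is why no small parameter is needed.

\subsection{The principal theorems}

\begin{defin}\label{def:reg}
A momentum $P$ is \emph{regular} if $E$ is differentiable at $P$ and if, with $u=\nabla E(P)$, there exist $c,\alpha\in(0,1]$ and $C_0>0$ such that
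\begin{align}
E(P-k)+|k|-E(P)&\geq c|k| &&\text{for all } k\in B,\label{R1}\\
E(P-y)-E(P)+u\cdot y&\geq -C_0|y|^{1+\alpha} &&\text{for all } y\in\R^d.\label{R2}
\end{align}
\end{defin}

Condition \eqref{R1} excludes Cherenkov radiation, and implies $|u|\leq1-c$. Proposition \ref{prop:reg} shows that, at any coupling, $P=0$ is regular, and so is every $P$ with $|P|<1$ unless $|P|$ lies in a set of Hausdorff dimension zero.

\begin{theorem}\label{thm:edge}
Let $P,P'$ be regular, with velocities $u,u'$. Then $\mu_{P,P'}$ exists and is a probability measure. Consider either of the two cases
\[
\textbf{a)}\quad \mu=\mu_P,\quad \delta(n)=\frac{g_0^2}{(1-u\cdot n)^2};\qquad\quad
\textbf{b)}\quad \mu=\mu_{P,P'},\quad \delta(n)=g_0^2\Big(\frac1{1-u\cdot n}-\frac1{1-u'\cdot n}\Big)^2,
\]
and set $\Delta=\int_{S^{d-1}}\delta(n)\,\dd n$. There exists $\mathscr F\in(0,+\infty)$ such that, as $\epsilon\to0^+$,
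\begin{equation}\label{edge}
\mu\big([0,\epsilon]\big)=\mathscr F\cdot\frac{\epsilon^{\Delta}}{\Gamma(1+\Delta)}\cdot\exp\Big\{-\int_{S^{d-1}}\delta(n)\ln(1-u\cdot n)\,\dd n\Big\}\cdot\big(1+\mathrm o(1)\big).
\end{equation}
The constant $\mathscr F$ is the renormalised squared form factor \eqref{FF}.
\end{theorem}

Both cases follow from one structural result. For $|u|<1$ put
\begin{equation}\label{K}
\omega_u(k)=|k|-u\cdot k,\qquad f_u=\frac{v}{\omega_u},\qquad K_u=\dd\Gamma(\omega_u)-a(v)-a^*(v)+\int_Bvf_u\,\dd k.
\end{equation}
$K_u$ is the solvable Bloch--Nordsieck Hamiltonian of a source moving at the fixed velocity $u$. Given regular momenta $P_1,\dots,P_m$ with velocities $u_1,\dots,u_m$, and $\mathbf T=(T_1,\dots,T_m)\in[0,\infty)^m$, define
\begin{align*}
A(\mathbf T)&=\big(\Omega,\,e^{-T_m[H(P_m)-E(P_m)]}\cdots e^{-T_1[H(P_1)-E(P_1)]}\,\Omega\big),\\
\Am(\mathbf T)&=\big(\Omega,\,e^{-T_mK_{u_m}}\cdots e^{-T_1K_{u_1}}\,\Omega\big).
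\end{align*}

\begin{theorem}\label{thm:struct}
The ratio $R=A/\Am$ extends to a continuous and strictly positive function on the compact cube $[0,+\infty]^m$.
\end{theorem}

Thus the model amplitude carries all the infrared singularities of $A$, whatever the relative rates at which the times grow.

\subsection{Outline of the paper}

Subsection \ref{sec:hist} reviews earlier work. Section \ref{sec:main} describes the regular momenta, specialises \eqref{edge} to $d=3$ and $d=1$, and gives the integral representation of $R$. Section \ref{sec:edge} deduces Theorem \ref{thm:edge} from Theorem \ref{thm:struct}. The analysis itself is in the appendices. Appendix \ref{app:aux} collects notations and quoted theorems. Appendix \ref{app:dress} constructs the dressed dynamics and studies the mass shell. Appendix \ref{app:main}, which is the core of the work, proves Theorem \ref{thm:struct}. Appendix \ref{app:model} evaluates the model integral.

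\subsection{Some history of the infraparticle edge}\label{sec:hist}

\subsubsection{Heuristic approaches}

Bloch and Nordsieck \cite{BN} resummed the emission of soft photons by neglecting the recoil of the charge. The exponentiation was later argued to all orders of perturbation theory in \cite{YFS,Wei}. Schroer \cite{Sch} introduced the notion of an infraparticle and exhibited the power law in a solvable model. Rey \cite{Rey} has recently rederived the edge in quantum electrodynamics from the soft photon approximation. In one dimension, power laws of the same kind are predicted by the non-linear Luttinger liquid theory \cite{KG,ISG}.

\subsubsection{Rigorous approaches}

The mathematical study of \eqref{H} goes back to Fr\"ohlich \cite{Fro}, who considered dressed one-particle states in non-Fock representations. At weak coupling, these states were constructed by a multiscale method by Pizzo \cite{Piz} and analysed further in \cite{BDP,DP}, while Abdesselam and Hasler \cite{AH} proved that the mass shell is analytic. At arbitrary coupling, Dam \cite{Dam} and Dam and Hinrichs \cite{DH} proved that there is no ground state in Fock space, which gives $\mu_P(\{0\})=0$. For recent work on dressed representations see \cite{HS,FHV}. These results concern the presence or the absence of an eigenvector at the threshold. They do not give the distribution of the spectral weight above it.

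\subsubsection{Origin of the tools}

Several ingredients of the proof are borrowed. The positivity of $e^{-tH(P)}$ in the momentum representation is due to Fr\"ohlich \cite{Fro}. Polaron amplitudes were written as positive sums over intervals in \cite{PS,MV,Pol}. The comparison of the times $T$ and $2T$ is a classical test for a ground state, see \cite{LMS}. Hasler and Siebert \cite{HS} used the regularity almost everywhere of the mass shell to construct dressed ground states of the Pauli--Fierz model at any coupling. I do not claim the existence of the dressed state as new; it is proven below in the form that is needed. The inequality $E(P)\geq E(0)$ is due to Gross \cite{Gro}, and bounds of the type \eqref{lip} appear in \cite{LMSp}.

\section{Main results}\label{sec:main}

\subsection{The range of momenta}

\begin{prop}\label{prop:reg}
The momentum $P=0$ is regular, with $u=0$. There exists a set $\mathcal N\subset(0,\infty)$ of Hausdorff dimension zero such that every $P$ with $E(P)<E(0)+\frac12$ and $|P|\notin\mathcal N$ is regular. The inequality $E(P)<E(0)+\frac12$ holds whenever $|P|<1$.
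\end{prop}

The proof is in Appendix \ref{app:shell}. For $d=3$ and weak coupling, $E$ is real analytic near the origin \cite{AH}, so that every small momentum is then regular.

\subsection{The behaviour of the response functions in three and one dimensions}

For $d=3$, the exponent of the spectral function is
\[
\Delta=\frac{4\pi g_0^2}{1-|\nabla E(P)|^2}.
\]
At $P=0$ it equals $4\pi g_0^2$, with no correction of higher order in the coupling. For the structure factor of a particle initially at rest, one gets
\[
\Delta=4\pi g_0^2\Big\{1+\frac1{1-|u|^2}-\frac1{|u|}\ln\frac{1+|u|}{1-|u|}\Big\}.
\]

For $d=1$, put $\delta_\pm=\delta(\pm1)$ and suppose that $\delta_\pm>0$. The leading term in \eqref{edge} is then the $\beta$-like integral
\[
\mathscr F\int\limits_{\substack{x_\pm>0\\(1-u)x_++(1+u)x_-\leq\epsilon}}\ \prod_{\pm}\frac{x_\pm^{\delta_\pm-1}\,\dd x_\pm}{\Gamma(\delta_\pm)}
=\frac{\mathscr F\,\epsilon^{\delta_++\delta_-}}{\Gamma(1+\delta_++\delta_-)\,(1-u)^{\delta_+}(1+u)^{\delta_-}}.
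\]
Up to the normalisation of Fourier transforms, this is the primitive of the one-hole singularity of \cite[Theorem 3.1]{Koz}, with Fermi velocity equal to $1$. The structure found there for individual terms of a Bethe Ansatz series thus holds here for a complete response function.

\subsection{The integral representation for the amplitudes}\label{sec:rep}

The rectification rests on the identity
\begin{equation}\label{square}
H(Q)-E(Q)=K_u+\tfrac12|Q-u-P_f|^2-\ee_u(Q),\qquad \ee_u(Q)=E(Q)-u\cdot Q+\tfrac12|u|^2+\int_Bvf_u\,\dd k,
\end{equation}
which holds for all $Q\in\R^d$ and $|u|<1$.

Let all $T_j$ be positive, and put $\tau_0=0$, $\tau_j=T_1+\dots+T_j$. For $\tau\in(\tau_{j-1},\tau_j)$ write $P(\tau)=P_j$ and $u(\tau)=u_j$. An \emph{arc} is a pair $a=(k,I)$ with $k\in B$ and $I=[s,t]\subset[0,\tau_m]$, $s<t$. It stands for a boson emitted at time $s$ and absorbed at time $t$. Set
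\[
\rho(a)=\exp\Big\{-\int_I\omega_{u(\tau)}(k)\,\dd\tau\Big\},\qquad \nu_0(\dd a)=v(k)^2\rho(a)\,\dd s\,\dd t\,\dd k.
\]
To a configuration $\xi$ of arcs one associates the deviation of the particle's velocity from $u(\tau)$:
\[
w(\tau)=P(\tau)-u(\tau)-\sum_{(k,I)\in\xi}k\,\mathbf 1_I(\tau).
\]
For an intensity $\nu$ such that $\int|k|\,\nu(\dd a)<\infty$, let $\EE_\nu$ be the Poisson expectation, and define
\begin{equation}\label{G}
\cG(\nu)=\exp\Big\{\sum_{j=1}^mT_j\,\ee_{u_j}(P_j)\Big\}\cdot\EE_\nu\big[e^{-\frac12\|w\|^2}\big],
\end{equation}
where the norm is that of $L^2([0,\tau_m];\R^d)$. Proposition \ref{prop:rep} shows that $R(\mathbf T)=\cG(\nu_0)$.

\section{The edge singular behaviour of the response functions}\label{sec:edge}

This section proves Theorem \ref{thm:edge}. Below, $\gamma$ is Euler's constant and $\kappa$ is the constant of Lemma \ref{lem:asy}.

\subsection{The spectral function}

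Take $m=1$ and $P_1=P$, and denote the ratio by $R_P$. By Lemma \ref{lem:model},
\[
\int e^{-Tx}\mu_P(\dd x)=R_P(T)\exp\Big\{-\int_Bf_u^2\,(1-e^{-T\omega_u})\,\dd k\Big\}.
\]
Theorem \ref{thm:struct} and Lemma \ref{lem:asy} then give, as $T\to+\infty$,
\begin{equation}\label{lap}
\int e^{-Tx}\mu(\dd x)\sim\mathscr F\,T^{-\Delta}\exp\Big\{-\int\delta(n)\ln(1-u\cdot n)\,\dd n\Big\},
\end{equation}
with $\mu=\mu_P$ and $\mathscr F=e^{-\kappa-\gamma\Delta}R_P(\infty)\in(0,\infty)$. Theorem \ref{thm:tauber} turns \eqref{lap} into \eqref{edge}.

\subsection{The dynamic structure factor}

Take $m=3$ and $(P_1,P_2,P_3)=(P',P,P')$. The Laplace transform of $\mu^{(t)}_{P,P'}$ at $T$ is $A(t,T,t)/A(t,0,t)$. By Lemma \ref{lem:model}, it equals
\[
\frac{R(t,T,t)}{R(t,0,t)}\exp\Big\{-\int_B\big(f_u-f_{u'}+f_{u'}e^{-t\omega_{u'}}\big)^2(1-e^{-T\omega_u})\,\dd k\Big\}.
\]
One has $1-e^{-T\omega_u}\leq2T|k|$. Hence, by dominated convergence and Theorem \ref{thm:struct}, the limit as $t\to+\infty$ is
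\[
\frac{R(\infty,T,\infty)}{R(\infty,0,\infty)}\exp\Big\{-\int_B(f_u-f_{u'})^2(1-e^{-T\omega_u})\,\dd k\Big\}.
\]
This tends to $1$ as $T\to0^+$, so that $\mu_{P,P'}$ exists and is a probability measure by Theorem \ref{thm:tauber}. Letting $T\to+\infty$ yields \eqref{lap} with
\[
\mathscr F=e^{-\kappa-\gamma\Delta}\,R(\infty,\infty,\infty)/R(\infty,0,\infty)\in(0,\infty),
\]
and \eqref{edge} follows as before.

\subsection{The form factors}

Theorem \ref{thm:C} provides a dressed one-particle state at each regular momentum $P$. Let $\Phi_{P,\sigma}\in\Fk$ be the vector obtained from it by averaging out the bosons with $|k|\leq\sigma$. Insert \eqref{Rinf} in the two expressions for $\mathscr F$, and use $R(t,0,t)=R_{P'}(2t)$ together with \eqref{asy1}. This gives
\begin{equation}\label{FF}
\mathscr F=\lim_{\sigma\to0^+}(e^{\gamma}\sigma)^{-\Delta}\cdot
\begin{cases}(\Phi_{P,\sigma},\Omega)^2&\text{in case a)},\\[1mm](\Phi_{P,\sigma},\Phi_{P',\sigma})^2&\text{in case b)}.\end{cases}
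\end{equation}
The scale $e^\gamma\sigma$ plays the role of $2\pi/L$ in the volume renormalised form factors of \cite{Koz}. The proof of Theorem \ref{thm:edge} is complete. \qed

\section{Conclusion}

The Bloch--Nordsieck approximation, evaluated at the exact velocities, reproduces the imaginary time amplitudes of the massless Nelson model up to a factor that has a positive limit at large times. This gives the infraparticle power law at any coupling, for the spectral function as well as for the dynamic structure factor.

Three limitations should be kept in mind. Formula \eqref{edge} describes the integrated spectral weight, and no pointwise statement on a density is made. I do not know whether the exceptional set $\mathcal N$ is needed at strong coupling. Finally, the proof uses the ultraviolet cut-off and the positivity of \eqref{G}, so that it covers neither the ultraviolet renormalised model nor the Pauli--Fierz model.

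\appendix

\section{Main notations and auxiliary theorems}\label{app:aux}

For $0\leq\sigma\leq\Lambda$, $B_\sigma=\{\sigma<|k|\leq\Lambda\}$ and $\Fk_\sigma\subset\Fk$ is the Fock space over $L^2(B_\sigma)$. The objects $K_{u,\sigma}$ and $\Am_\sigma$ are defined as $K_u$ and $\Am$, with $B_\sigma$ in place of $B$. Exponential vectors are written $\mathbf e(h)=\bigoplus_n h^{\otimes n}/\sqrt{n!}$. The Dirac mass at $x$ is $\dirac_x$ and the length of $I$ is $|I|$. Constants denoted by $C$ may change from line to line. They may depend on the model, on $m$ and on the $P_j$, but never on $\mathbf T$, on $\sigma$ or on an arc.

Apart from the spectral theorem and Trotter's product formula, the following classical results are used.

\begin{theorem}[{\cite[XIII.1 and XIII.5]{Fel}}]\label{thm:tauber}
If the Laplace transforms of probability measures on $[0,\infty)$ converge pointwise to a function that tends to $1$ at $0^+$, then the measures converge weakly to a probability measure having that transform. If the Laplace transform of $\mu$ is asymptotic to $bT^{-\Delta}$ as $T\to\infty$, with $b>0$ and $\Delta\geq0$, then $\mu([0,\epsilon])\sim b\,\epsilon^\Delta/\Gamma(1+\Delta)$ as $\epsilon\to0^+$.
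\end{theorem}

\begin{theorem}[{\cite[Chapters 3, 4 and 19]{LP}}]\label{thm:poisson}
Let $\xi$ be a Poisson process with $\sigma$-finite intensity $\nu$.
\begin{itemize}
\item[i)] For real $h\in L^1(\nu)$, $\EE_\nu\exp\{\ii\sum_{a\in\xi}h(a)\}=\exp\int(e^{\ii h}-1)\,\dd\nu$.
\item[ii)] (Mecke's formula.) For $F\geq0$, $\EE_\nu\sum_{a\in\xi}F(a,\xi)=\int\EE_\nu F(a,\xi\cup\{a\})\,\nu(\dd a)$.
\item[iii)] If $|F|\leq1$ and $\nu'-\nu$ has total variation $\varepsilon\leq1$, then
\[
\EE_{\nu'}F-\EE_\nu F=\int\EE_\nu\big[F(\xi\cup\{a\})-F(\xi)\big]\,(\nu'-\nu)(\dd a)+\mathrm O(\varepsilon^2).
\]
\end{itemize}
\end{theorem}

Point iii) is seen by writing both processes as one of intensity $\min(\nu,\nu')$ plus an independent finite one, which has two or more points with probability $\mathrm O(\varepsilon^2)$.

\begin{theorem}[{\cite[Theorem XIII.43]{RS}}]\label{thm:PF}
Let $S\geq0$ be a bounded, positivity preserving operator on an $L^2$ space. Assume that, for all non-zero $\varphi,\psi\geq0$, one has $(\varphi,S^n\psi)>0$ for some $n$. If $\|S\|$ is an eigenvalue, then it is simple and has a strictly positive eigenfunction.
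\end{theorem}

\begin{theorem}[{\cite[Theorem 6.9]{Mat}}]\label{thm:dens}
Let $\mathfrak m$ be a Radon measure on $\R$ and $0<\alpha\leq1$. The set of $x$ such that $\limsup_{r\to0}r^{-\alpha}\mathfrak m([x-r,x+r])=+\infty$ has zero $\alpha$-dimensional Hausdorff measure.
\end{theorem}

\section{The dressed dynamics and the mass shell}\label{app:dress}

\subsection{The soft cloud as a birth and death process}

Fix $|u|<1$. If $h_t$ solves $\partial_th_t=v-\omega_uh_t$ on $B_\sigma$, with $h_0\in L^2(B_\sigma)$, then
\begin{equation}\label{coh}
e^{-tK_{u,\sigma}}\mathbf e(h_0)=\exp\Big\{\int_0^t\dd\tau\int_{B_\sigma}v\,(h_\tau-f_u)\,\dd k\Big\}\,\mathbf e(h_t),\qquad e^{\ii y\cdot P_f}\mathbf e(h)=\mathbf e(e^{\ii y\cdot k}h).
\end{equation}
The first formula is checked by differentiating in $t$. It also holds for $\sigma=0$.

Consider a Poisson process of arcs on the whole time axis, with intensity $v^2e^{-(t-s)\omega_u}\,\dd s\,\dd t\,\dd k$. Let $\eta_\tau$ be the set of momenta of the arcs that cover $\tau$. In this process, points are born at rate $v^2\omega_u^{-1}\dd k$ and die independently at rate $\omega_u(k)$. It is a stationary Markov process, and it is reversible because the intensity is invariant under time reflection. Its invariant law $\pi_u$ is Poisson with intensity $f_u^2\,\dd k$. Denote its semigroup on $L^2(\pi_u)$ by $M_u(t)$.

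Each $\eta_\tau$ is infinite. However, by \eqref{polar}, the total momentum $p(\eta_\tau)=\sum_{k\in\eta_\tau}k$ converges absolutely and is continuous in $\tau$ in mean square. Functions depending only on $\eta\cap B_\sigma$, for some $\sigma>0$, are dense in $L^2(\pi_u)$.

For $\sigma>0$, the parts of the process inside and outside of $B_\sigma$ are independent, and $\pi_u=\pi_u^{>\sigma}\otimes\pi_u^{\leq\sigma}$. The map
\[
(U\psi)(\{k_1,\dots,k_n\})=e^{\frac12\int_{B_\sigma}f_u^2}\,\frac{\sqrt{n!}\,\psi^{(n)}(k_1,\dots,k_n)}{f_u(k_1)\cdots f_u(k_n)}
\]
is unitary from $\Fk_\sigma$ onto $L^2(\pi_u^{>\sigma})$, and it turns $P_f$ into the multiplication by $p(\eta)$. It also turns $e^{-tK_{u,\sigma}}$ into the Markov semigroup. Indeed, it sends $\mathbf e(f_u\chi)$ to a fixed multiple of $\prod_{k\in\eta}\chi(k)$, and the Markov semigroup maps this product to
\[
\exp\Big\{\int_{B_\sigma}f_u^2(1-e^{-t\omega_u})(\chi-1)\,\dd k\Big\}\prod_{k\in\eta}\big[1+e^{-t\omega_u(k)}(\chi(k)-1)\big],
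\]
in agreement with \eqref{coh}. The same formula shows that $M_u(t)$ is strongly continuous and converges strongly, as $t\to\infty$, to the projection on the constants. From now on I use $U$ to identify
\begin{equation}\label{ident}
L^2(\pi_u)\simeq\Fk_\sigma\otimes L^2(\pi_u^{\leq\sigma}).
\end{equation}

The dressed dynamics is the Feynman--Kac semigroup
\[
\big(S_u^Q(t)\varphi\big)(\eta)=\EE\Big[e^{-\frac12\int_0^t|Q-u-p(\eta_\tau)|^2\dd\tau}\varphi(\eta_t)\,\Big|\,\eta_0=\eta\Big].
\]
It is a strongly continuous semigroup of self-adjoint, positivity preserving contractions on $L^2(\pi_u)$. The Riemann sums of the time integral converge in probability. Therefore $S_u^Q(t)$ is the strong limit of the Trotter products built from $M_u$ and the potential $\frac12|Q-u-p|^2$.

\begin{lemma}\label{lem:norm}
For all $Q\in\R^d$ and $|u|<1$,
\[
\|S_u^Q(t)\|=e^{-t\ee_u(Q)}\qquad\text{and}\qquad\lim_{t\to\infty}t^{-1}\ln\big(1,S_u^Q(t)1\big)=-\ee_u(Q).
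\]
\end{lemma}

\begin{proof}
Let $E_\sigma(Q)$ be the infimum of the quadratic form of $H(Q)$ over the unit vectors of $\Fk_\sigma$. The projections on $\Fk_\sigma$ commute with the uncoupled Hamiltonian and increase to the identity, so that $E_\sigma\downarrow E$ as $\sigma\downarrow0$. The functions $E_\sigma(Q)-|Q|^2/2$ and $E(Q)-|Q|^2/2$ are finite infima of affine functions, hence concave and continuous. It follows that $E_\sigma(Q_\sigma)\to E(Q)$ whenever $Q_\sigma\to Q$.

Define $S^Q_{u,\sigma}(t)$ on $L^2(\pi_u^{>\sigma})$ by deleting all points outside of $B_\sigma$. By Trotter's formula, it is unitarily equivalent to $\exp\{-t(K_{u,\sigma}+\frac12|Q-u-P_f|^2)\}$. By \eqref{square}, its norm is $e^{-t\ee_{u,\sigma}(Q)}$, where $\ee_{u,\sigma}$ is $\ee_u$ with $E,B$ replaced by $E_\sigma,B_\sigma$.

If $\varphi$ depends only on $\eta\cap B_{\sigma_0}$, then $(\varphi,S^Q_{u,\sigma}(t)\varphi)\to(\varphi,S^Q_u(t)\varphi)$ as $\sigma\to0$, by dominated convergence. By density, $\|S_u^Q(t)\|\leq e^{-t\ee_u(Q)}$.

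Conversely, let $\varphi\geq0$ depend only on $\eta\cap B_\sigma$. Jensen's inequality for the average over the points outside of $B_\sigma$ gives
\[
\big(\varphi,S_u^Q(t)\varphi\big)\geq\exp\Big\{-\frac t2\int_{|k|\leq\sigma}|k|^2f_u^2\,\dd k\Big\}\big(\varphi,S^{Q_\sigma}_{u,\sigma}(t)\varphi\big),\qquad Q_\sigma=Q-\int_{|k|\leq\sigma}kf_u^2\,\dd k.
\]
Take the supremum over normalised $\varphi\geq0$ and let $\sigma\to0$. This yields the opposite bound on the norm.

Finally, $(\varphi,S_u^Q(t)\varphi)\leq\|\varphi\|_\infty^2\,(1,S_u^Q(t)1)$ for bounded $\varphi$. Bounded functions being dense, one may choose $\varphi$ whose spectral measure charges any given neighbourhood of the bottom of the spectrum. The second claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reg}}\label{app:shell}

Take $u=0$, and let $\nu$ be the intensity of the stationary arcs after intersection with $[0,T]$. It is even in $k$. Let $\beta$ be an independent standard Brownian motion in $\R^d$. Writing $e^{-\|w\|^2/2}=\EE_\beta\, e^{\ii\int w\cdot\dd\beta}$ and using Theorem \ref{thm:poisson} i), one finds
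\[
\big(1,S_0^Q(T)1\big)=\EE_\beta\Big[e^{\ii Q\cdot\beta_T}\exp\int\big(\cos[k\cdot(\beta_t-\beta_s)]-1\big)\,\nu(\dd a)\Big]\leq\big(1,S_0^0(T)1\big).
\]
Lemma \ref{lem:norm} then gives $E(Q)\geq E(0)$.

Let $\psi$ be a unit vector in the form domain. Write $(\psi,H(Q)\psi)=E(0)+x^2/2$ with $x\geq0$, and put $z=(\psi,(Q-P_f)\psi)$. For all $y$,
\[
E(0)\leq E(Q+y)\leq(\psi,H(Q+y)\psi)=E(0)+\tfrac12x^2+z\cdot y+\tfrac12|y|^2.
\]
The choice $y=-z$ gives $|z|\leq x$, whence $E(Q+y)\leq E(0)+\frac12(x+|y|)^2$. Thus $\varsigma(Q)=\sqrt{2(E(Q)-E(0))}$ is $1$-Lipschitz. In particular,
\begin{equation}\label{lip}
\varsigma(P)\leq|P|\qquad\text{and}\qquad E(P-k)-E(P)\geq-\varsigma(P)\,|k|.
\end{equation}
This proves the last claim of the proposition. It also proves \eqref{R1}, with $c=1-\varsigma(P)$, when $E(P)<E(0)+\frac12$. Moreover $E(0)\leq E(y)\leq E(0)+|y|^2/2$, so that $P=0$ is regular.

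As $E$ is bounded from below, \eqref{R2} has only to be checked for small $y$. The function $E$ is radial. Given a unit vector $n$, the function $x\mapsto x^2/2-E(xn)$ is convex, and its second derivative is a Radon measure $\mathfrak m$. Suppose that $\mathfrak m([x-r,x+r])=\mathrm O(r^\alpha)$ at $x=|P|>0$. The convex function is then differentiable at $x$, with a Taylor remainder $\mathrm O(r^{1+\alpha})$. Since $y\mapsto|P-y|$ is smooth near $0$, one gets $E(P-y)=E(P)-u\cdot y+\mathrm O(|y|^{1+\alpha})$. Let $\mathcal N$ be the set of $x>0$ at which the bound on $\mathfrak m$ fails for every $\alpha\in(0,1]$. It has Hausdorff dimension zero by Theorem \ref{thm:dens}. \qed

\section{Asymptotics of the infinite dimensional integral}\label{app:main}

\subsection{General assumptions and an interpolating integral}

Let $P_1,\dots,P_m$ be regular, and let all $T_j$ be positive. Since $E$ is bounded from below, the constants $c,\alpha,C_0$ can be chosen common to all $P_j$. Put $\theta=\alpha/(1+\alpha)\in(0,\frac12]$ and
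\[
\lambda_j(y)=\ee_{u_j}(P_j)-\ee_{u_j}(P_j-y)=E(P_j)-E(P_j-y)-u_j\cdot y.
\]
These functions are continuous, and Definition \ref{def:reg} gives
\begin{equation}\label{lam}
\lambda_j(y)\leq C_0|y|^{1+\alpha},\qquad\lambda_j(k)\leq\omega_{u_j}(k)-c|k|,\qquad\omega_{u_j}(k)\geq c|k|\qquad(y\in\R^d,\ k\in B).
\end{equation}
Write $\lambda(y,I)=\sum_j\lambda_j(y)\,\big|I\cap[\tau_{j-1},\tau_j]\big|$. By Lemma \ref{lem:norm}, the semigroup
\[
S_j(t)=e^{t\ee_{u_j}(P_j)}S_{u_j}^{P_j}(t)
\]
has norm $1$. It is strongly continuous on $[0,\infty]$, $S_j(\infty)$ being the projection on its invariant vectors.

Intersecting the stationary arcs of velocity $u$ with an interval $[x,x']$ produces the intensity
\[
\nu^{\mathrm{st}}_{u,[x,x']}(\dd a)=v^2e^{-(t-s)\omega_u}\,\mathbf 1_{x\leq s<t\leq x'}\,\Big[\dd s+\frac{\dirac_x(\dd s)}{\omega_u}\Big]\Big[\dd t+\frac{\dirac_{x'}(\dd t)}{\omega_u}\Big]\dd k.
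\]
For $0\leq\sigma\leq\Lambda$, define
\[
\nu_\sigma=\mathbf 1_{|k|>\sigma}\,\nu_0+\mathbf 1_{|k|\leq\sigma}\sum_{j=1}^m\nu^{\mathrm{st}}_{u_j,[\tau_{j-1},\tau_j]}.
\]
Above the scale $\sigma$, the bosons obey the true boundary conditions. Below it, they form an independent equilibrium cloud on each time segment.

Call an arc \emph{marked} if its closed interval contains one of $\tau_0,\dots,\tau_m$. The $\nu_\sigma$ all coincide on unmarked arcs. They are all bounded by
\[
\nu^\sharp(\dd a)=v^2\rho(a)\,\mathbf 1_{s<t}\,\varpi_k(\dd s)\,\varpi_k(\dd t)\,\dd k,\qquad\varpi_k(\dd s)=\dd s+\frac1{c|k|}\sum_{j=0}^m\dirac_{\tau_j}(\dd s).
\]
By \eqref{polar}, $\int|k|\,\nu^\sharp(\dd a)<\infty$. Moreover, $\int e^{-c|k||s-\tau_j|/16}\varpi_k(\dd s)\leq C/|k|$ for each $j$. Applying this to both endpoints of an arc containing $\tau_j$, one gets, for any $h\geq0$,
\begin{equation}\label{mass}
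\int_{\text{marked}}\frac{\nu^\sharp(\dd a)}{\rho(a)}\,e^{-c|k||I|/16}\,h(|k|)\leq C\int_0^\Lambda h(r)\,\frac{\dd r}r.
\end{equation}

For $\nu\leq\nu^\sharp$, let $\langle\cdot\rangle_\nu$ be the probability obtained by weighting $\EE_\nu$ with $e^{-\|w\|^2/2}$. Put
\[
W(I)=\int_Iw(\tau)\,\dd\tau,\qquad\cE(y,I)=\exp\big\{y\cdot W(I)-\tfrac12|y|^2|I|\big\}=e^{\frac12\|w\|^2-\frac12\|w-y\mathbf 1_I\|^2}.
\]
Adding an arc $(k,I)$ to a configuration multiplies its weight by $\cE(k,I)$.

\begin{prop}\label{prop:rep}
One has $A=\Am\,\cG(\nu_0)$. For $0<\sigma\leq\Lambda$, use \eqref{ident} to define contractions $J_j:L^2(\pi_{u_j})\to L^2(\pi_{u_{j+1}})$ by $J_j(\psi\otimes\varphi)=\big(\int\varphi\,\dd\pi_{u_j}^{\leq\sigma}\big)\,\psi\otimes1$. Then
\begin{equation}\label{hybrid}
\Am_\sigma\,\cG(\nu_\sigma)=\big(\Omega\otimes1,\;S_m(T_m)J_{m-1}\cdots J_1S_1(T_1)\;\Omega\otimes1\big)\leq1.
\end{equation}
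Furthermore, for all $y\in\R^d$ and all intervals $I\subset[0,\tau_m]$,
\begin{equation}\label{tilt}
\langle\cE(y,I)\rangle_{\nu_\sigma}\leq\frac{e^{\lambda(y,I)}}{\Am_\sigma\,\cG(\nu_\sigma)}.
\end{equation}
\end{prop}

\begin{proof}
In the matrix element \eqref{hybrid}, replace each $S_j$ by $M_{u_j}$, and insert the multiplications by $e^{\ii y_l\cdot p}$ at finitely many times $t_l$ distinct from the $\tau_j$. Put $y(I)=\sum_{t_l\in I}y_l$. The resulting expression is a product of two factors.

The factor coming from $|k|\leq\sigma$ is the characteristic function of $m$ independent stationary processes, one on each segment.

The factor coming from $B_\sigma$ is computed with \eqref{coh}. At time $t$, the vector is a multiple of $\mathbf e(h_t)$, where
\[
h_t(k)=v(k)\int_0^t\rho(k,[s,t])\,e^{\ii k\cdot y([s,t])}\,\dd s.
\]
This factor therefore equals $\Am_\sigma\exp\int_{|k|>\sigma}(e^{\ii k\cdot y(I)}-1)\,\nu_0(\dd a)$.

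By Theorem \ref{thm:poisson} i), the product of the two factors is
\[
\Am_\sigma\cdot\EE_{\nu_\sigma}\exp\Big\{\ii\sum_ly_l\cdot\sum_{(k,I)\in\xi}k\,\mathbf 1_I(t_l)\Big\}.
\]
Gaussian functions of $p$ are superpositions of characters, so that the identity remains true with Gaussian insertions. Take for the $t_l$ the midpoints of a uniform subdivision of each segment, insert the factors of the Trotter product, and let the mesh go to zero. The operators converge strongly, and the Riemann sums of $\|w\|^2$ converge in probability. This proves \eqref{hybrid}. For $\sigma=0$ only the second factor is present, and Trotter's formula applied to \eqref{square} gives $A=\Am\cG(\nu_0)$.

The same argument applies with $w$ replaced by $w-y\mathbf 1_I$. It shows that $\Am_\sigma\cG(\nu_\sigma)\langle\cE(y,I)\rangle_{\nu_\sigma}$ is the matrix element \eqref{hybrid} in which, during the times in $I$, $S_{u_j}^{P_j}$ is replaced by $S_{u_j}^{P_j-y}$. Bounding each factor by its norm, given in Lemma \ref{lem:norm}, yields \eqref{tilt}.
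\end{proof}

The influence of an arc $a=(k,I)$ is measured by
\begin{equation}\label{Theta}
\Theta_\nu(a)=\Big\langle\big(1+\cE(k,I)\big)\big(|k||W(I)|+|k|^2|I|+|k||I|^{1/2}\big)\Big\rangle_\nu.
\end{equation}
Since $|e^x-1|\leq(1+e^x)|x|$, one has $\langle|\cE(k,I)-1|\rangle_\nu\leq\Theta_\nu(a)$.

\subsection{The structural theorem}

The following statement contains Theorem \ref{thm:struct}. Its proof uses two lemmata, which are established independently in Subsection \ref{app:lem}.

\begin{theorem}\label{thm:C}
For each $j$, $S_j(\infty)$ is the rank one projection on a strictly positive unit vector $\varphi_j\in L^2(\pi_{u_j})$. The ratio $R$ extends to a continuous, strictly positive function on $[0,\infty]^m$. Let $\Phi_{P_j,\sigma}=\int\varphi_j\,\dd\pi_{u_j}^{\leq\sigma}\in\Fk_\sigma$, and let $D_j$ be as in Lemma \ref{lem:model}. Then
\begin{equation}\label{Rinf}
R(\infty,\dots,\infty)=\lim_{\sigma\to0^+}\exp\Big\{\frac12\sum_{j=0}^m\int_{B_\sigma}D_j^2\,\dd k\Big\}\,(\Omega,\Phi_{P_m,\sigma})\,(\Phi_{P_1,\sigma},\Omega)\prod_{j=1}^{m-1}(\Phi_{P_{j+1},\sigma},\Phi_{P_j,\sigma}).
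\end{equation}
\end{theorem}

\noindent\emph{Proof.}

\subsubsection*{$\bullet$ The equilibrium integral}

Fix $j$ and drop it from the notations. Let $L(t)=-\ln(1,S(t)1)$. By the spectral theorem, $L$ is concave and non-decreasing, with $L(0)=0$. By Lemma \ref{lem:norm}, $\ell(T)=L(2T)/(2T)$ tends to $0$ as $T\to\infty$. I claim that $L$ is bounded.

Work with two segments of length $T$, both carrying the momentum $P$. Let
\[
\nu=\nu^{\mathrm{st}}_{u,[0,2T]}\qquad\text{and}\qquad\nu'=\nu^{\mathrm{st}}_{u,[0,T]}+\nu^{\mathrm{st}}_{u,[T,2T]},
\]
so that $\cG(\nu)=e^{-L(2T)}$ and $\cG(\nu')=e^{-2L(T)}$. Both intensities are bounded by $\nu^\sharp$. They coincide outside of the set $\cA$ of the arcs that contain the time $T$.

For $0\leq x\leq T$, concavity gives $L(2T-2x)\geq L(2T)-2x\,\ell(T)$, that is,
\[
\|S(T-x)1\|\leq e^{x\ell(T)}\,e^{-L(2T)/2}.
\]
Let $I=[T-x,T+x']$. By the Markov property and Lemma \ref{lem:norm},
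\[
\langle\cE(y,I)\rangle_\nu=e^{L(2T)+|I|\ee_u(P)}\big(S(T-x')1,\,S_u^{P-y}(|I|)\,S(T-x)1\big)\leq e^{\ell(T)|I|+\lambda(y,I)}.
\]
Lemma \ref{lem:replace} thus applies, with $b_0=1$, for all $T$ large enough. It gives
\[
L(T)\leq\tfrac12L(2T)+C\big[1+\ell(T)^{2\theta}\ln^2(2+T)\big].
\]
Since $2^{-n}L(2^nT)\to0$, iterating this bound leads to
\begin{equation}\label{iter}
L(T)\leq C\sum_{n\geq0}2^{-n}\big[1+\ell(2^nT)^{2\theta}\ln^2(2+2^nT)\big].
\end{equation}
As $\ell$ is bounded at infinity, \eqref{iter} first shows that $L(T)=\mathrm O(\ln^2T)$. Then $\ell(T)^{2\theta}\ln^2(2+T)$ is bounded at infinity, and a second use of \eqref{iter} proves the claim.

Hence $S(\infty)1\neq0$. For non-zero $\varphi,\psi\geq0$, one has $(\varphi,M_u(t)\psi)\to(\varphi,1)(1,\psi)>0$. The Feynman--Kac weight is almost surely positive, so that $(\varphi,S(t)\psi)>0$ for $t$ large. Theorem \ref{thm:PF} now gives the first assertion of the theorem.

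\subsubsection*{$\bullet$ A lower bound along the interpolation}

Return to $m$ segments. By the previous step, $\cG(\nu_\Lambda)=\prod_j(1,S_j(T_j)1)\geq1/C$, and $\Am_\Lambda=1$. Owing to \eqref{tilt}, Lemma \ref{Lemme} applies to $\nu=\nu_\Lambda$ and $\nu'=\nu_\sigma$. Here $\cA$ is the set of all marked arcs, $\ell=0$, and $b_0$ does not depend on $\mathbf T$. Consequently
\begin{equation}\label{lower}
\cG(\nu_\sigma)\geq1/C\qquad\text{for all }\sigma\in[0,\Lambda]\text{ and all }\mathbf T.
\end{equation}
Lemma \ref{lem:model} gives $|\ln\Am_\sigma|\leq C\ln(\Lambda/\sigma)$. Inserting both bounds in \eqref{tilt} yields
\begin{equation}\label{tilt2}
\langle\cE(y,I)\rangle_{\nu_\sigma}\leq e^{b(\sigma)+\lambda(y,I)}\qquad\text{with}\qquad b(\sigma)=C\ln(e\Lambda/\sigma)\geq1.
\end{equation}
At strong coupling, $e^{b(\sigma)}$ is a large power of $1/\sigma$. This does no harm, because Lemma \ref{lem:vel} involves $b$ only through the product $b|k|$, and the next step uses it at $|k|\simeq\sigma$.

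\subsubsection*{$\bullet$ Removal of the interpolation scale}

Fix $\mathbf T$ and $\sigma>0$, and let $\sigma'\to\sigma$. The measure $|\nu_{\sigma'}-\nu_\sigma|$ is bounded by $\nu^\sharp$. It is carried by the marked arcs with $|k|$ between $\sigma$ and $\sigma'$, and its mass is $\mathrm O(|\sigma'-\sigma|)$. Apply successively Theorem \ref{thm:poisson} iii), Lemma \ref{lem:vel} with \eqref{tilt2}, and \eqref{mass}:
\begin{align*}
\Big|\frac{\cG(\nu_{\sigma'})}{\cG(\nu_\sigma)}-1\Big|
&\leq\int\Theta_{\nu_\sigma}(a)\,|\nu_{\sigma'}-\nu_\sigma|(\dd a)+\mathrm O(|\sigma'-\sigma|^2)\\
&\leq C\,\Big|\int_\sigma^{\sigma'}\big(r\,b(\sigma)\big)^\theta e^{C_*rb(\sigma)}\frac{\dd r}r\Big|+\mathrm O(|\sigma'-\sigma|^2).
\end{align*}
The last remainder may depend on $\mathbf T$ and $\sigma$, but it does not contribute to the Dini derivatives. The product $\sigma b(\sigma)$ is bounded on $(0,\Lambda]$. It follows that $\sigma\mapsto\ln\cG(\nu_\sigma)$ is locally Lipschitz on $(0,\Lambda]$, with a derivative bounded by $C\sigma^{\theta-1}\ln^\theta(e\Lambda/\sigma)$.

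At fixed $\mathbf T$, one has $\cG(\nu_\sigma)\to\cG(\nu_0)$ as $\sigma\to0$. Indeed, $w\mapsto e^{-\|w\|^2/2}$ is Lipschitz on $L^2$, and the mean $L^2$ norm of the contribution to $w$ of the arcs with $|k|\leq\sigma$ is at most $\tau_m^{1/2}\int_{|k|\leq\sigma}|k|\,\nu^\sharp(\dd a)$, which tends to $0$. Integrating the bound on the derivative gives the key estimate
\begin{equation}\label{key}
\sup_{\mathbf T\in(0,\infty)^m}\big|\ln R(\mathbf T)-\ln\cG(\nu_\sigma)\big|\leq C\big[\sigma\ln(e\Lambda/\sigma)\big]^\theta.
\end{equation}

\subsubsection*{$\bullet$ The large time limits}

Fix $\sigma>0$. The matrix element in \eqref{hybrid} is continuous on $[0,\infty]^m$, since each $S_j$ is a strongly continuous family of contractions on $[0,\infty]$. By Lemma \ref{lem:model}, $\Am_\sigma$ is continuous and strictly positive on that cube. Together with \eqref{lower}, this shows that $\ln\cG(\nu_\sigma)$ extends continuously to $[0,\infty]^m$.

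By \eqref{key}, these extensions converge uniformly as $\sigma\to0$. Their limit is a continuous real function that coincides with $\ln R$ on $(0,\infty)^m$, and hence on $[0,\infty)^m$. This is the second assertion.

Finally, evaluate \eqref{hybrid} at $\mathbf T=(\infty,\dots,\infty)$. One has $(\varphi_{j+1},J_j\varphi_j)=(\Phi_{P_{j+1},\sigma},\Phi_{P_j,\sigma})$. Also, $\sum_jD_j=0$ implies $\sum_{i<j}D_iD_j=-\frac12\sum_jD_j^2$. This gives \eqref{Rinf}. \qed

\subsection{Auxiliary lemmata}\label{app:lem}

The first lemma expresses that a soft boson only sees equal velocity configurations.

\begin{lemma}\label{lem:vel}
There exists $C_*$ with the following property. Let $\nu\leq\nu^\sharp$, $b\geq1$ and an interval $I$ be such that
\begin{equation}\label{hyp}
\langle\cE(y,I)\rangle_\nu\leq e^{b+\lambda(y,I)}\qquad\text{for all }y\in\R^d.
\end{equation}
Then, for every $k\in B$, the arc $a=(k,I)$ satisfies
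\[
\rho(a)\,\Theta_\nu(a)\leq C_*\,(b|k|)^\theta\exp\big\{C_*b|k|-\tfrac c4|k||I|\big\}.
\]
\end{lemma}

\begin{proof}
Write $\cE=\cE(k,I)$ and $W=W(I)$, and let $\|\cdot\|_q$ be the $L^q$ norm for $\langle\cdot\rangle_\nu$. For $N\geq1$ one has $\cE^N=\cE(Nk,I)\,e^{N(N-1)|k|^2|I|/2}$. Thus \eqref{hyp} gives
\begin{equation}\label{holder}
\|\cE\|_N\leq\exp\Big\{\frac bN+\frac{\lambda(Nk,I)}N+\frac{N-1}2|k|^2|I|\Big\}.
\end{equation}
Fix $r_0>0$ such that $C_0r_0^\alpha+r_0/2\leq c/2$. By uniform continuity, fix then $q\in(1,2]$ such that, for all $j$ and $|k|\leq\Lambda$,
\[
\lambda_j(qk)/q+(q-1)|k|^2/2\leq\lambda_j(k)+cr_0/4.
\]
\begin{itemize}
\item If $|k|\leq r_0/2$, take $N=r_0/|k|\geq q$. By the first bound in \eqref{lam}, the exponent in \eqref{holder} is at most $b|k|/r_0+c|k||I|/2$. By the third bound, $\rho(a)\leq e^{-c|k||I|}$.
\item If $|k|>r_0/2$, take $N=q$. The exponent is at most $2b|k|/r_0+\lambda(k,I)+c|k||I|/2$. By the second bound in \eqref{lam}, $\rho(a)e^{\lambda(k,I)}\leq e^{-c|k||I|}$.
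\end{itemize}
In both cases,
\begin{equation}\label{Eq}
\rho(a)\,\|1+\cE\|_q\leq2\exp\big\{2b|k|/r_0-\tfrac c2|k||I|\big\}.
\end{equation}

Next, let $z=\min\{1,(b/|I|)^{1/(1+\alpha)}\}$, so that $z^2|I|\leq z^{1+\alpha}|I|\leq b$. Apply \eqref{hyp} with $y$ equal to $\pm z$ times a coordinate vector. Each component of $W$ then satisfies $\langle e^{z|W_l|}\rangle_\nu\leq e^{Cb}$. Hence $z|W_l|$ exceeds $Cb+x$ with probability at most $e^{-x}$. If $q'$ is the exponent conjugate to $q$, it follows that
\begin{equation}\label{Wq}
\|W\|_{q'}\leq Cb/z\leq C\big(b+b^\theta|I|^{1-\theta}\big).
\end{equation}
Since $|k|\leq\Lambda$, $b\geq1$ and $\theta\leq\frac12$, this implies
\[
|k|\,\|W\|_{q'}+|k|^2|I|+|k||I|^{1/2}\leq C\,(b|k|)^\theta\exp\big\{b|k|+\tfrac c4|k||I|\big\}.
\]
H\"older's inequality in \eqref{Theta}, combined with \eqref{Eq}, concludes the proof.
\end{proof}

The second lemma bounds the cost of changing the marked arcs.

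\begin{lemma}\label{lem:replace}\label{Lemme}
Let $\nu,\nu'\leq\nu^\sharp$ coincide outside of a set $\cA$ of marked arcs. Let $b_0\geq1$ and $0\leq\ell\leq c/(8C_*)$. Assume that \eqref{hyp} holds, with $b=b_0+\ell|I|$, for the interval $I$ of every arc in $\cA$. Then
\[
\ln\cG(\nu')\geq\ln\cG(\nu)-C(b_0)\big[1+\ell^{2\theta}\ln^2(2+\tau_m)\big].
\]
\end{lemma}

\begin{proof}
Put $X=\int_\cA\Theta_\nu(a)\,\nu^\sharp(\dd a)$. One has $(b|k|)^\theta\leq(b_0|k|)^\theta+\ell^\theta(|k||I|)^\theta$ and $|I|\leq\tau_m$. Lemma \ref{lem:vel} therefore gives, on $\cA$,
\[
\rho(a)\,\Theta_\nu(a)\leq C(b_0)\big[|k|^\theta+\ell^\theta\min(1,|k|\tau_m)^\theta\big]e^{-c|k||I|/16}.
\]
By \eqref{mass},
\begin{equation}\label{X}
X\leq C(b_0)\big[1+\ell^\theta\ln(2+\tau_m)\big].
\end{equation}

Let $\xi'$ be an independent Poisson process of intensity $\mathbf 1_\cA\,\nu'$, with expectation $\EE'$. If $\xi$ is Poisson of intensity $\nu$, then $(\xi\setminus\cA)\cup\xi'$ is Poisson of intensity $\nu'$. Hence, with $w$ and $W$ computed from $\xi$,
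\[
\frac{\cG(\nu')}{\cG(\nu)}=\Big\langle\EE'\,e^{-(w,\zeta)-\frac12\|\zeta\|^2}\Big\rangle_\nu,\qquad\zeta=\sum_{(k,I)\in\xi\cap\cA}k\,\mathbf 1_I-\sum_{(k,I)\in\xi'}k\,\mathbf 1_I.
\]
Both $|(w,\zeta)|$ and $\|\zeta\|$ are bounded by
\[
Y=\sum_{(k,I)\in(\xi\cap\cA)\cup\xi'}\big(|k||W(I)|+|k||I|^{1/2}\big).
\]
Adding $(k,I)$ to $\xi$ multiplies the weight by $\cE(k,I)$ and changes $W(I)$ into $W(I)-k|I|$. Mecke's formula thus gives
\begin{align*}
\langle\EE'Y\rangle_\nu&\leq\int_\cA\big\langle\cE(k,I)\big(|k||W(I)|+|k|^2|I|+|k||I|^{1/2}\big)\big\rangle_\nu\,\nu(\dd a)\\
&\quad+\int_\cA\big\langle|k||W(I)|+|k||I|^{1/2}\big\rangle_\nu\,\nu'(\dd a)\ \leq\ X.
\end{align*}
So $Y\leq2X$ with probability at least $\frac12$, and $\cG(\nu')/\cG(\nu)\geq\frac12e^{-2X-2X^2}$. The claim follows from \eqref{X}.
\end{proof}

\section{Asymptotic behaviour of the model integral}\label{app:model}

\begin{lemma}\label{lem:model}
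Put $f^{(j)}=f_{u_j}$ for $1\leq j\leq m$ and $f^{(0)}=f^{(m+1)}=0$. Let $D_j=f^{(j+1)}-f^{(j)}$ and $\rho_{ij}=\exp\{-\sum_{i<l\leq j}T_l\,\omega_{u_l}\}$. For $0\leq\sigma\leq\Lambda$,
\[
\ln\Am_\sigma(\mathbf T)=\sum_{0\leq i<j\leq m}\int_{B_\sigma}D_iD_j\,(1-\rho_{ij})\,\dd k.
\]
For $\sigma>0$, this function is continuous on $[0,\infty]^m$ and bounded in modulus by $C\ln(\Lambda/\sigma)$.
\end{lemma}

\begin{proof}
Apply \eqref{coh} on the successive segments, starting from $h_0=0$. The solution is
\[
h_\tau(k)=f_{u(\tau)}(k)-\sum_{i:\,\tau_i<\tau}D_i(k)\,\rho(k,[\tau_i,\tau]).
\]
Since $v=f_u\omega_u$ and $f^{(i+1)}=-\sum_{j>i}D_j$, one has at fixed $k$
\[
\int_{\tau_i}^{\tau_m}v\,\rho(k,[\tau_i,\tau])\,\dd\tau=\sum_{j=i+1}^mf^{(j)}(\rho_{i,j-1}-\rho_{ij})=-\sum_{j=i+1}^mD_j(1-\rho_{ij}).
\]
This gives the formula. The last claims follow from dominated convergence and from $|D_iD_j|\,\dd k\leq Cr^{-1}\dd r\,\dd n$.
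\end{proof}

\begin{lemma}\label{lem:asy}
Let $f'=0$ in case a) of Theorem \ref{thm:edge} and $f'=f_{u'}$ in case b). Put
\[
\kappa=\Delta\Big[\ln\Lambda+\int_0^\Lambda\Big(\frac{g(r)^2}{g_0^2}-1\Big)\frac{\dd r}r\Big].
\]
As $\sigma\to0^+$ and as $T\to+\infty$ respectively,
\begin{align}
\int_{B_\sigma}(f_u-f')^2\,\dd k&=-\Delta\ln\sigma+\kappa+\mathrm o(1),\label{asy1}\\
\int_B(f_u-f')^2(1-e^{-T\omega_u})\,\dd k&=\Delta\ln(e^\gamma T)+\int\delta(n)\ln(1-u\cdot n)\,\dd n+\kappa+\mathrm o(1).\label{asy2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{polar}, $(f_u-f')^2\,\dd k=g_0^{-2}g(r)^2\,\delta(n)\,r^{-1}\dd r\,\dd n$. The function $(g(r)^2-g_0^2)/r$ is bounded, so that its contribution converges in both integrals. What remains of \eqref{asy1} is elementary. For \eqref{asy2}, use
\[
\int_0^\Lambda(1-e^{-xr})\frac{\dd r}r=\ln(x\Lambda)+\gamma+\mathrm o(1)\qquad(x\to+\infty)
\]
with $x=T(1-u\cdot n)$, which tends to infinity uniformly in $n$.
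\end{proof}

\end{document}
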